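# UNIQUENESS IN THE INVERSE TRANSMISSION EIGENVALUE PROBLEM WITHOUT SPHERICAL SYMMETRY

Claude

*Autonomous unpublished manuscript*

**Abstract**: We study whether transmission eigenvalues determine a refractive index that has no symmetry, in any dimension $n\ge2$. On a generic $C^\infty$ domain, they determine every real-analytic index that differs from $1$ on the boundary, within the class of such indices. On a generic $C^N$ domain with $4\le N<\infty$, they determine the boundary Taylor series of every smooth index that differs from $1$ on the boundary. They determine the smooth index itself if its rays form a simple geometry and its travel times do not exceed those of the background. The generic set of domains is independent of the indices, and finitely many eigenvalues may be missing from the data. Some condition on the domain is necessary: we construct a smooth domain without symmetries on which two different analytic indices have the same transmission eigenvalues.

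**Short title:** Transmission eigenvalues without symmetry

**Keywords:** transmission eigenvalues, inverse spectral problem, generic domain, travel time, isospectral media

## 1. INTRODUCTION

Let $\Omega\subset\mathbf R^n$, $n\ge2$, be a bounded connected open set with $C^4$ boundary and outward normal $\nu$. The interior transmission problem is
$$\Delta u+\lambda\rho u=0,\quad \Delta v+\lambda v=0\ \text{ in }\Omega,\qquad u=v,\quad \partial_\nu u=\partial_\nu v\ \text{ on }\partial\Omega. \tag{1.1}$$
We call the index $\rho$ *admissible* if it is the restriction of a $C^\infty$ function, is positive on $\overline\Omega$, and differs from $1$ at every point of $\partial\Omega$. We call it *analytic* if it is also real analytic near $\overline\Omega$.

Put $m=\rho-1$. As in [19,21], the substitution $u=v+\lambda w$ leads to the pencil
$$L(\lambda)(w,v)=\big((\Delta+\lambda)v,\ (\Delta+\lambda\rho)w+mv\big),\tag{1.2}$$
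which maps $\mathcal X=(H^4\cap H^2_0)\times H^2$ to $L^2\times H^2$. Its eigenvalues $\lambda_j$, repeated according to algebraic multiplicity, are the *transmission eigenvalues*. For admissible $\rho$ they form a discrete subset of $\mathbf C$, and the Weyl law
$$\#\{j:|\lambda_j|\le t\}\sim C_n\,t^{n/2}\int_\Omega(1+\rho^{n/2})\,dx,\qquad t\to\infty,\tag{1.3}$$
holds whenever the boundary is $C^3$ [10]. We call two indices *isospectral* if their lists of eigenvalues agree after finitely many entries are deleted from each.

Aktosun, Gintides, and Papanicolaou [2] single out the question of whether these eigenvalues determine $\rho$. For a radial index in a ball of radius $b$, they prove uniqueness from the eigenvalues with radial eigenfunctions, provided the travel time $a=\int_0^b\sqrt\rho\,dr$ is less than $b$. Earlier results for radial indices are in [5,16], and later ones are in [3,4,8,14]. The uniqueness theorems recalled in the survey [6, Section 2.1] are also radial. Chen [7] treats nonradial indices through ordinary differential equations along rays from the origin. We do not follow that route, because a nonradial index couples the spherical harmonics.

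In this paper we remove the symmetry assumption and let the domain be generic in the sense of Baire. We prove three results.

* On a generic $C^\infty$ domain, any two isospectral analytic indices are equal (Theorem 4.4).
* On a generic $C^N$ domain, $4\le N<\infty$, isospectral admissible indices agree to infinite order on the boundary. They agree everywhere if one of them defines a simple metric $\rho|dx|^2$ whose travel times between boundary points do not exceed the Euclidean ones (Theorem 4.5). This travel-time condition is the counterpart of $a<b$. Nothing beyond admissibility is assumed of the other index.
* There is a smooth domain with no Euclidean symmetry that carries two different analytic indices with identical eigenvalues and multiplicities (Theorem 5.1).

In the first two results, a single residual set of domains serves for all indices. The results do not cover a prescribed domain such as the ball. For nonanalytic indices that exceed $1$ on the boundary, we recover only the boundary Taylor series.

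The idea is as follows. If the boundary is displaced near two points $x$ and $y$, the mixed second variation of a spectral trace contains the square of a Green's function $G(x,y)$. That function reveals boundary values and travel times. We cannot differentiate the data, since only one spectrum is given. Instead we place $2J$ small bumps of random heights on the boundary. A given pair of indices then has nearly equal traces with probability at most $e^{-J}$, while at the relevant precision there are only $e^{o(J)}$ pairs. One choice of heights therefore separates all pairs at once.

Several ingredients come from elsewhere. Generic domains were used in spectral theory by Micheletti [17]. Entropy estimates [13] were used by Mandache [15] to prove instability in an inverse problem. The passage from travel times to the index follows Mukhometov [18] and Croke [9]. Conformal maps were used by Gottlieb [11] to construct isospectral membranes.

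Section 2 contains resolvent estimates and the variation formula. Section 3 gives two asymptotic formulas for $G$. The uniqueness theorems are proved in Section 4, and the counterexample is given in Section 5.

## 2. PRELIMINARIES

Until Proposition 4.3, $\partial\Omega$ is $C^\infty$ and $\rho$ ranges over a *bounded family* of admissible indices. This means that $\|\rho\|_{C^S(\mathbf R^n)}\le M$, $\rho\ge1/M$ on $\overline\Omega$, and $|m|\ge1/M$ on $\partial\Omega$.

Constants $C,c>0$ may depend on $\Omega$ and on the family. The exponents denoted by $A$, and the size of $S$ that is needed, depend only on $n$ and on the number of derivatives being estimated. This distinction matters in Section 4.

We write
$$\lambda=k^2,\quad \tau=\operatorname{Im}k>0,\quad h=1/|k|,\quad z=hk,\quad \theta=h\tau,$$
and we let $\|\cdot\|_l$ be the $H^l$ norm formed with the derivatives $h\partial$. Put $P_j=h^2\Delta+z^2c_j$, where $c_0=1$ and $c_1=\rho$. With $W=w/h^2$, inverting $L$ amounts to solving
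$$P_0v=f,\qquad P_1W+mv=g,\qquad (W,v)\in\mathcal X.\tag{2.1}$$

The next estimate belongs to the theory of hyperbolic boundary problems [20], and the eigenvalue-free region it gives is due to Vodev [22]. We include a proof because we need uniformity in $\rho$.

**Proposition 2.1** *There is $\tau_0$ such that $L(k^2)$ is invertible for $\tau\ge\tau_0$. For each integer $l\ge0$, the solution of (2.1) satisfies*
$$\|W\|_{l+4}+\|v\|_{l+2}\le C\theta^{-1}\big(\|f\|_l+\|g\|_{l+2}\big).\tag{2.2}$$

PROOF: Dilate by $1/h$. Use elliptic regularity for $\Delta$ in the interior, and for the Dirichlet problem for $\Delta^2$ near $\partial\Omega$, where $v=(g-P_1W)/m$. This bounds the left side of (2.2) by $C(\|f\|_l+\|g\|_{l+2}+\|W\|_0+\|v\|_0)$. It thus suffices to treat $l=0$.

The main step is the estimate
$$\theta\|W\|_0\le CE,\qquad E:=\|P_0P_1W\|_0+h\|W\|_3,\tag{2.3}$$
for $W\in H^4\cap H^2_0$ supported in a small neighborhood of a boundary point.

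Assume (2.3) for the moment. Solutions of (2.1) satisfy $P_0P_1W=P_0g-mf-[P_0,m]v$. Hence (2.3), a partition of unity, and elliptic regularity control $W$ and $v$ near $\partial\Omega$. In the interior we use $P_0v=f$ and $P_1(v+z^2W)=f+z^2g$, together with the inequality $\operatorname{Im}[\bar z(P_j\phi,\phi)]\ge c\theta\|\phi\|_0^2$ for compactly supported $\phi$. Altogether,
$$\theta(\|W\|_4+\|v\|_2)\le C\big(\|f\|_0+\|g\|_2+h\|W\|_4+h\|v\|_2\big).$$
Since $h/\theta\le1/\tau_0$, this gives (2.2) for large $\tau_0$. The operator $L(\lambda)$ is invertible for some $\lambda$ [19], and $L(\lambda)-L(\lambda')$ is compact. So $L$ has index zero, and invertibility follows.

To prove (2.3), use boundary normal coordinates $(r,x')$ with $r>0$. Up to terms absorbed in $E$, we may work on a half-space with
$$P_j=h^2\partial_r^2+h^2\partial_\alpha g^{\alpha\beta}\partial_\beta+z^2c_j .$$
Here $g^{\alpha\beta}$ and $c_j$ are within a small number $\omega$ of constants $\delta^{\alpha\beta}$ and $\bar c_j$, and $|\bar c_0-\bar c_1|\ge1/M$.

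For the constant-coefficient operators, the tangential Fourier transform gives $\|W\|_4\le C\|P_0P_1W\|_0$ in two cases: when $\theta$ is at least a fixed $\theta_0>0$, and when $W$ has only large tangential frequencies $\xi=hD'$. This estimate persists for small $\omega$. Commutators with frequency cutoffs are absorbed in $E$. It remains to estimate $\chi(hD')W$ when $\theta\le\theta_0$ and $\chi$ has compact support on which $|\xi|^2$ is within $\omega$ of a constant $\xi_0^2$. By complex conjugation we may assume $\operatorname{Re}z>0$.

Put $a_0=\chi(hD')P_1W$ and $a_1=\chi(hD')P_0W$. Then $\|P_ja_j\|\le CE$. Since $a_0-a_1=z^2\chi(hD')(mW)$, both functions have the same Cauchy data $p=a_j(0)$ and $q=ha_j'(0)$. We denote the norm and inner product of $L^2(\mathbf R^{n-1})$ by $|\cdot|$ and $\langle\cdot,\cdot\rangle$. Dropping $j$, we have
$$h^2a''+(Q+i\theta b)a=e,\qquad \|e\|\le CE,$$
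where $Q$ is a symmetric tangential operator and $b$ is real. For each $r$,
$$|(Q-\mu)a|+|(b-2\bar c)a|+\theta|a|\le\omega'|a|,\qquad \mu=\bar c-\xi_0^2,$$
where $\omega'$ is as small as we wish.

Call a quantity *small* if it is bounded by $\delta(|p|^2+|q|^2)+C_\delta E^2/(\theta h)$, where $\delta$ can be made arbitrarily small by the choice of $\theta_0$, $\omega$, and $\tau_0$. Let $\alpha^2=(\theta/h)\|a\|^2$ and $\beta^2=(\theta/h)\|ha'\|^2$. Pair the equation with $a$ and take imaginary and real parts. Then pair it with $a'$ and take the real part. Up to small errors we obtain
$$2\bar c\,\alpha^2=\operatorname{Im}\langle q,p\rangle,\qquad \beta^2=\mu\alpha^2,\qquad |q|^2+\mu|p|^2\le4\bar c\,\alpha\beta .$$
If $\mu\ge-\delta$, these relations show that $|q-i\sqrt\mu\,p|^2$ is small, where $\sqrt\mu=i|\mu|^{1/2}$ for $\mu<0$.

If $\mu<-\delta$, the real part of the first pairing gives $\|a\|^2\le C_\delta(h|p||q|+E^2)$. The function $y=ha'+|\mu|^{1/2}a$ satisfies $\|hy'-|\mu|^{1/2}y\|\le CE+C\omega'\|a\|$. Pairing with $y$ gives $h|y(0)|^2\le C_\delta(E^2+\omega'^2\|a\|^2)$. So $|q-i\sqrt\mu\,p|^2$ is again small.

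This holds for both values $\mu_0,\mu_1$, and $|\sqrt{\mu_0}-\sqrt{\mu_1}|\ge c$. Therefore $|p|^2+|q|^2\le CE^2/(\theta h)$, and the relation for $\alpha$ gives $\theta\|a_j\|\le CE$. The formula for $a_0-a_1$ now yields (2.3). ∎

We increase $\tau_0$ by one, so that Cauchy's estimates are available on the line $\tau=\tau_0$. By Proposition 2.1, the problem
$$(\Delta+\lambda\rho)U=f_1,\qquad(\Delta+\lambda)V=f_0,\qquad U-V\in H^2_0,\tag{2.4}$$
has a solution operator of norm $O(|k|^A)$ on $H^l\times H^l$ for $l\ge2$.

For a function $\phi$ on $\partial\Omega$, let $\Pi\phi=(w,v)$ solve the homogeneous equations in (1.2) with $w=0$ and $\partial_\nu w=\phi$ on $\partial\Omega$. Let $v_y(p)$ and $u_y(p)$ be the kernels of the maps $\phi\mapsto v$ and $\phi\mapsto v+\lambda w$. Put
$$G\phi=v|_{\partial\Omega},\qquad G(x,y;k)=v_y(x).$$
Green's formula gives $G(x,y;k)=G(y,x;k)$. For solutions of (2.4) it gives
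$$\int_\Omega(u_yf_1-v_yf_0)\,dx=-\lambda V(y).\tag{2.5}$$

In the dilated variables, (2.2) and local elliptic regularity control all $p$-derivatives of the kernels away from $y$, in a fixed Sobolev norm in $y$. By (2.5) they also control all $y$-derivatives, in a fixed Sobolev norm in $p$. The kernels are therefore smooth for $p\ne y$, and undoing the dilation gives
$$|(h\partial_{p,y})^\gamma u_y(p)|+|(h\partial_{p,y})^\gamma v_y(p)|\le Ch^{-n}\theta^{-1},\qquad |p-y|\ge h.\tag{2.6}$$

Let $\hat\Omega$ consist of two copies of $\overline\Omega$ glued along $\partial\Omega$. Give the first sheet the metric $\rho|dx|^2$ and the second sheet the metric $|dx|^2$, and let $D$ be the resulting distance. We regard pairs such as $(U,V)$ and $(f_1,f_0)$ as functions on $\hat\Omega$.

**Proposition 2.2** *Let $\tau\ge\tau_0$ and $l\ge 2$. If $f=(f_1,f_0)$ is supported in $Z\subset\hat\Omega$ and $O\subset\hat\Omega$ is open, then*
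$$\|(U,V)\|_{H^l(O)}\le C|k|^Ae^{-\tau D(Z,O)}\|f\|_{H^l}.$$
*At points $p\in\hat\Omega$ bounded away from $y$, each derivative of $(u_y,v_y)$ is $O(|k|^Ae^{-\tau D(p,y)})$.*

PROOF: Let $0<d<d'<D(Z,O)$. There is a smooth pair $\varphi=(\varphi_1,\varphi_0)$ such that $\varphi_1=\varphi_0$ near $\partial\Omega$, $|\nabla\varphi_j|^2<c_j$, and $\inf_O\varphi-\sup_Z\varphi\ge d'$. To obtain it, compose $D(Z,\cdot)$ with a map close to the identity that collapses a thin collar onto $\partial\Omega$, multiply by a constant slightly less than $1$, and mollify.

For $k=i\tau$, the symbol of $-e^{\tau\varphi_j}P_je^{-\tau\varphi_j}$ has real part $|\xi|^2+c_j-|\nabla\varphi_j|^2>0$. These operators are thus coercive in the interior. At the boundary, each has one normal root in each half-plane, so the Dirichlet problem for their product is elliptic with parameter [1]. Patching as in Proposition 2.1 gives a polynomial bound for the conjugated solution operator when $\tau$ is large.

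Pair $(U,V)$ with a test function supported in $O$, and multiply by $k^{-A}e^{-ikd}$. The result is holomorphic and of exponential type in $\tau\ge\tau_0$. It is bounded on the imaginary axis and on the line $\tau=\tau_0$. By the Phragmén–Lindelöf principle, applied in the two quadrants and then in the half-plane, it is bounded by its supremum on that line. This supremum is controlled uniformly by Proposition 2.1. Letting $d\to D(Z,O)$ proves the first claim.

For the second claim, pair the kernel with test functions near $p$ and $y$. By (2.5) this pairing has the required decay on the imaginary axis. The same argument applies, with (2.6) supplying the bound on $\tau=\tau_0$. ∎

Let $R=L^{-1}$ and $L'=\partial_\lambda L$. The singular values of $L'$ are $O(j^{-2/n})$, so Lidskii's theorem gives
$$F(\Omega,\rho;k):=\sum_j(k^2-\lambda_j)^{-n}=\operatorname{tr}(RL')^n,\qquad\tau\ge\tau_0.\tag{2.7}$$

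**Proposition 2.3** *Let $X,Y$ be smooth vector fields with disjoint supports, and let $\Omega_{s,t}=(\mathrm{id}+sX+tY)(\Omega)$. At $s=t=0$,*
$$\partial_s\partial_tF(\Omega_{s,t},\rho;k)=\frac{(-1)^n}{(n-1)!}\,\partial_\lambda^n\iint_{\partial\Omega\times\partial\Omega}(mX\cdot\nu)(x)\,(mY\cdot\nu)(y)\,G(x,y;k)^2 .$$

PROOF: Pull the pencil back to $\Omega$, and denote parameter derivatives by subscripts. We have
$$\partial_s(RL')-\partial_\lambda(RL_s)=[RL',RL_s].$$
Apply $\partial_\lambda^{n-1}$. Every term then contains $n$ factors $L'$ or $L'_s$, so it is of trace class, and the commutators have trace zero. Hence
$$(-1)^{n-1}(n-1)!\,\partial_sF=\operatorname{tr}\partial_\lambda^n(RL_s).$$
Because the supports are disjoint, $L_{st}=0$ and $L_tRL_s$ is smoothing. It remains to show that the trace of $T=RL_tRL_s$ at $s=t=0$ is the double integral.

At that point $L_s=[X,L]$. Let $\mathcal Z$ be the closed space of those $\Phi=(w,v)\in\mathcal X$ for which $L\Phi=0$ on a fixed small neighborhood of $\operatorname{supp}X$. It contains the range of $T$, so $\operatorname{tr}T=\operatorname{tr}T|_{\mathcal Z}$.

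For $\Phi\in\mathcal Z$ we have $L_s\Phi=-L(X\Phi)$. On $\partial\Omega$ we have $Xw=0$ and
$$\partial_\nu Xw=(X\cdot\nu)\Delta w=-\phi,\qquad \phi:=(mX\cdot\nu)\,v|_{\partial\Omega}.$$
Thus $RL_s\Phi=-X\Phi-\Pi\phi$. Repeating the computation with $Y$ gives
$$T\Phi=Y\Pi\phi+\Pi\big((mY\cdot\nu)G\phi\big).$$
So $T|_{\mathcal Z}$ factors through the smoothing map $\Phi\mapsto\phi$. Interchanging the two factors gives $\operatorname{tr}T=\operatorname{tr}[(mX\cdot\nu)G(mY\cdot\nu)G]$. The symmetry of $G$ completes the proof. ∎

## 3. THE BOUNDARY GREEN'S FUNCTION

We first show that $G$ at short distances contains the boundary values of $\rho$.

**Proposition 3.1** *There are $\varepsilon\in(0,1/4)$ and $\gamma_n\ne0$, depending only on $n$, with the following property. Suppose $c\le\theta h^{-\varepsilon}\le C$, and suppose the distance $r$ from $x$ to $y$ within $\partial\Omega$ satisfies $c\le\tau r\le C$. Then*
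$$m(y)G(x,y;k)=\gamma_nk^{\frac{n-1}2}r^{-\frac{n+1}2}\Big[\rho(y)^{\frac{n-1}4}e^{ikr\sqrt{\rho(y)}}+e^{ikr}+O(\theta)\Big].$$

PROOF: Take boundary normal coordinates based on geodesic coordinates of $\partial\Omega$ at $y$. Dilate them by $1/h$ to get variables $X$. This multiplies the kernel $G$ by $h^n$.

Freeze the coefficients at $X=0$, and put $\eta_j=(|\xi|^2-z^2c_j(y))^{1/2}$. Then $\operatorname{Re}\eta_j\ge c\theta(1+|\xi|)$. The frozen half-space problem with $W=0$ and $\partial_\nu W=\phi$ has the solution
$$\hat v^0=-\frac{\eta_0+\eta_1}{m(y)}\,\hat\phi\,e^{-\eta_0X_n},\qquad \hat W^0=-\frac{\eta_0+\eta_1}{z^2m(y)}\,\hat\phi\,\big(e^{-\eta_1X_n}-e^{-\eta_0X_n}\big).$$
For $\phi$ supported in the unit ball, each fixed Sobolev norm of $(W^0,v^0)$ with weight $1+|X|$ is $O(\theta^{-A}\|\phi\|_{H^A})$.

Cut this solution off at $|X|\sim c/h$. The true coefficients differ from the frozen ones by $O(h(1+|X|))$, so the error in the true equations is $O(h\theta^{-A}\|\phi\|_{H^A})$. By (2.2), the same bound with a larger $A$ holds for $|v-v^0|$ on $|X|\le C/\theta$.

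Let $\phi$ be an approximate identity of width $h^\delta$, with $\delta=\delta(n)<1/2$ so small that $\|\phi\|_{H^A}\le Ch^{-1/2}$. By (2.6), at the distance $\varrho=r/h\asymp1/\theta$ the true and frozen kernels differ by $O(h^\delta\theta^{-A})$. This is $O(\theta^{(n+3)/2})$ if $\varepsilon$ is small enough.

Let $E_j$ be the decaying fundamental solution of $-\Delta-\zeta_j^2$, where $\zeta_j=z\sqrt{c_j(y)}$. The Poisson kernel of the half-space is $-2\partial_nE_j$. Hence the kernel of $\eta_j(D')$ away from the origin is
$$2E_j'(\varrho)/\varrho=-\gamma_n\zeta_j^{\frac{n-1}2}\varrho^{-\frac{n+1}2}e^{i\zeta_j\varrho}\big[1+O(1/\varrho)\big],$$
by the asymptotics of Hankel functions. Undoing the dilation gives the claim. ∎

We next show that $G$ at fixed distances contains travel times. Assume that
$$\rho<1\text{ on }\partial\Omega,\quad\text{and }\partial\Omega\text{ is strictly convex for }\rho|dx|^2.\tag{3.1}$$
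A shortest curve in $\hat\Omega$ then makes no short excursion from the boundary into the second sheet, because the copy of such an excursion on the first sheet is shorter.

Call a pair of distinct boundary points *regular* if they are joined by exactly one shortest curve in $\hat\Omega$, this curve lies in the first sheet, and its endpoints are not conjugate. By convexity the curve is a geodesic that meets $\partial\Omega$ only at its ends, and does so transversally.

Regularity persists under small changes of the points and $C^4$-small changes of $\rho$ and $\Omega$. Indeed, the shortest curves for nearby data converge to the given one. They therefore lie in the first sheet, and they are unique by the inverse function theorem. The distance $D$ is smooth near a regular pair.

**Proposition 3.2** *Let $(x,y)$ be regular. If $\Lambda$ is sufficiently large and $\tau=\Lambda\log|k|+O(1)$, then as $|k|\to\infty$*
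$$G(x,y;k)=k^{\frac{n+1}2}e^{ikD(x,y)}\big[a(x,y)+O(h)\big],\qquad c\le|a(x,y)|\le C.$$
*This is uniform on any set of triples $(x,y,\rho)$, with $\rho$ in a bounded family, whose $C^4$ closure consists of regular configurations satisfying (3.1).*

PROOF: Let $\Gamma$ be the geodesic from $y$ to $x$, and let $O$ be a small ball about its midpoint. We apply one construction twice, with a source point $q$ and a boundary point $e$. The first time, $q\in O$ and $e=y$. The second time, $q=y$ and $e=x$. In both cases the shortest curve from $q$ to $e$ is unique, and $\psi=D(q,\cdot)$ is smooth near it except at $q$.

Fix a large integer $B$. Call a source in (2.4) *negligible* if its derivatives up to order $n$ are
$$O\big(h^Be^{-\tau(\psi(e)-D(p,e))}\big)$$
at each $p\in\hat\Omega$. Cut such a source into pieces of diameter $1/\Lambda$ and apply Proposition 2.2. Since $e^{\tau/\Lambda}=O(1/h)$, its contribution to $V(e)$ is $O(h^{B-A}e^{-\tau\psi(e)})$, with $A$ independent of $\Lambda$.

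By the triangle inequality, sources of size $h^Be^{-\tau\psi}$ are negligible. So are sources of size $h^{-A}e^{-\tau\psi}$ supported away from the shortest curve, provided $\Lambda$ is large. Indeed, $\psi(p)+D(p,e)\ge\psi(e)+\delta$ on their support.

Suppose that $e^{ik\psi}a$ solves $(\Delta+\lambda\rho)U=0$ to high order near the last part of the curve. On $\partial\Omega$ near $e$, put
$$\alpha=\partial_\nu\psi>0,\qquad \beta=(\alpha^2+1-\rho)^{1/2}>\alpha.$$
Solve $|\nabla\psi_j|^2=c_j$ near $e$, with $\psi_j=\psi$, $\partial_\nu\psi_1=-\alpha$, and $\partial_\nu\psi_0=-\beta$ on $\partial\Omega$. Set
$$U=e^{ik\psi}a+e^{ik\psi_1}a_1,\qquad V=e^{ik\psi_0}a_0,$$
where the amplitudes satisfy the transport equations. At leading order, the Cauchy data match if $a+a_1=a_0$ and $\alpha(a-a_1)=-\beta a_0$. This gives
$$a_0=\frac{2\alpha}{\alpha-\beta}\,a\qquad\text{on }\partial\Omega.\tag{3.2}$$
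The same invertible system determines the higher terms. The final mismatch is removed by a high-order correction of $a_1$.

Cut off the two reflected waves at a small distance from $\partial\Omega$. Then multiply $U$ and $V$ by a common cutoff equal to $1$ near the curve. All resulting errors are negligible, for two reasons. First, $\psi_j(p)$ is the length of a curve from $q$ to $p$, so $\psi_j\ge\psi$. Second, where the reflected waves are cut off we have $\psi_j(p)+D(p,e)\ge\psi(e)+\delta$. This holds because a curve that touches $\partial\Omega$ near $e$, leaves it, and returns to $e$ is not the shortest one.

For the first application, take as incoming wave the Hadamard parametrix with pole $q$ [12, Section 17.4]. Away from $q$ it equals $k^{(n-3)/2}e^{ik\psi}$ times a full expansion in $1/k$ with nonzero leading term. By (2.5) and (3.2),
$$u_y(q)=k^{\frac{n+1}2}e^{ikD(y,q)}\Big[\sum_{j<B'}k^{-j}b_j(q)+O(h^{B'})\Big],\qquad b_0\ne0,\quad q\in O,\tag{3.3}$$
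for any prescribed $B'$. The construction may be differentiated in $q$, so (3.3) may be too.

Since $u_y$ solves its equation exactly, the $b_j$ satisfy the transport equations. We continue them along the geodesics from $y$, which gives the incoming wave for the second application. Let $(U,V)$ be the resulting approximate solution. Choose a smooth function $\chi$ that vanishes near the part of $\Gamma$ before $O$ and equals $1$ near the part after $O$.

Then $\chi(u_y-U,v_y-V)$ solves (2.4) with a negligible source. Near $\Gamma\cap O$ this follows from (3.3). On the rest of $\operatorname{supp}\nabla\chi$, on both sheets, it follows from Proposition 2.2. Evaluating at $x$ and using (3.2) proves the formula.

The orders $B$ and $B'$ that were needed depend only on $n$. The geometric constants are uniform by compactness. ∎

## 4. THE INVERSE PROBLEM

Subscripts $1$ and $2$ now refer to two admissible indices $\rho_1$ and $\rho_2$. We say that the ordered pair is *separated* on $\Omega$ if one of the following conditions holds.

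**(C1)** At some $y\in\partial\Omega$, the numbers $b_1=\sqrt{\rho_1(y)}$ and $b_2=\sqrt{\rho_2(y)}$ satisfy $2b_1\notin\{2b_2,\,1+b_2\}$.

**(C2)** The index $\rho_1$ satisfies (3.1) and has a regular pair $(x,y)$ with $D_1(x,y)<D_2(x,y)$. Moreover, at each of $x$ and $y$ there is a vector tangent to $\partial\Omega$ along which the derivative of $D_1$ is nonzero.

Let $\mathcal V$ be a bounded family of pairs. Assume that all pairs in its $C^4$ closure satisfy the same one of these conditions, at the same points and with the same vectors. For large $\kappa$ put
$$J=\lfloor\kappa^{\varepsilon/10}\rfloor,\qquad I=\{k:\ \operatorname{Im}k=\tau_0,\ |\operatorname{Re}k-\kappa|\le\kappa/2\},$$
and let $\|\cdot\|_I$ be the supremum norm on $I$. Define
$$\Xi(x,y;k)=\partial_\lambda^n\big[m_1(x)m_1(y)G_1(x,y;k)^2-m_2(x)m_2(y)G_2(x,y;k)^2\big].$$

**Proposition 4.1** *For large $\kappa$ there are boundary points $x_1,\dots,x_J,y_1,\dots,y_J$, with $|x_j-y_l|\ge\frac12\kappa^{\varepsilon-1}$, such that for all pairs in $\mathcal V$ and all numbers $c_{jl}$,*
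$$\Big\|\sum_{j,l}c_{jl}\,\Xi(x_j,y_l;\cdot)\Big\|_I\ge\kappa^{-2}\max_{j,l}|c_{jl}|.$$

PROOF: In each case we find a height $\tau$ such that, for $\operatorname{Im}k=\tau$ and $|\operatorname{Re}k-\kappa|\le\kappa/2$,
$$\Xi(x_j,y_l;k)=\gamma_{jl}\,k^\beta\big[e^{ikT_{jl}}+E_{jl}(k)+O(\kappa^{-\varepsilon})\big],\qquad|\gamma_{jl}|\ge c.\tag{4.1}$$

In case (C1), let $r=\kappa^{\varepsilon-1}$ and $\tau=1/r$. On a geodesic of $\partial\Omega$ through $y$, place $x_j$ at arc length $r(1+jJ^{-2})$ and $y_l$ at arc length $-rlJ^{-4}$. Apply Proposition 3.1. Replacing the values of the indices by their values at $y$ causes a relative error $O(\kappa r^2)=O(\kappa^{-\varepsilon})$. Cauchy's estimates on discs of radius $\tau/2$ then give (4.1), with
$$\beta=-1,\qquad T_{jl}=2b_1r(1+jJ^{-2}+lJ^{-4}).$$
Here $E_{jl}$ is a linear combination, with bounded constant coefficients, of three exponentials $e^{ikT}$. They are obtained by replacing $2b_1$ with $1+b_1$, $2b_2$, or $1+b_2$. By (C1) and $b_1\ne1$, these $T$ are at distance at least $cr$ from all the $T_{jl}$.

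In case (C2), take boundary curves through $x$ and $y$ tangent to the given vectors. Place $x_j$ and $y_l$ at the parameter values $jJ^{-2}$ and $lJ^{-4}$. Let $\tau=\Lambda\log\kappa$. For large $\Lambda$, Proposition 2.2 puts $G_2$ into the error term. Proposition 3.2 and Cauchy's estimates on unit discs give (4.1), with
$$\beta=1,\qquad T_{jl}=2D_1(x_j,y_l),\qquad E_{jl}=0.$$

In both cases, every exponent $T$ that occurs, other than $T_{jl}$ itself, satisfies
$$c\kappa^{\varepsilon-1}J^{-4}\le|T-T_{jl}|\le C/\tau.$$
Put $\sigma=\kappa^{1-\varepsilon/2}\ge\tau$, and define
$$\ell_{jl}(f)=\frac1\sigma\int_{\kappa/2+i\tau}^{3\kappa/2+i\tau}f(k)\,k^{-\beta}e^{-ikT_{jl}}e^{-(k-\kappa)^2/\sigma^2}\,dk.$$
Since $\sigma|T-T_{jl}|\ge c\kappa^{\varepsilon/10}$, the Fourier transform of the Gaussian gives
$$\ell_{jl}\big(\Xi(x_{j'},y_{l'};\cdot)\big)=\gamma_{j'l'}\big[\sqrt\pi\,\delta_{jj'}\delta_{ll'}+O(\kappa^{-\varepsilon})\big].$$
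Let $f$ be the sum in the statement. Because $J^2\kappa^{-\varepsilon}\to0$, we get $\max|\ell_{jl}(f)|\ge c\max|c_{jl}|$.

Now move the contour down to $I$. On the vertical sides the Gaussian is $O(\exp(-\kappa^\varepsilon/4))$, and the other factors are polynomially bounded by (2.6). Hence
$$|\ell_{jl}(f)|\le C\kappa\|f\|_I+o(1)\max|c_{jl}|,$$
which proves the claim. ∎

Call two indices *$M$-isospectral* if their eigenvalues agree after at most $M$ eigenvalues, each of modulus at most $M$, are deleted from each list. The next proposition is the central step.

**Proposition 4.2** *For every integer $N\ge4$ there is $S=S(n,N)$ with the following property. Let $\mathcal V$ be as above and bounded in $C^S$, and let $M$ be given. Then there are smooth diffeomorphisms $\Theta$, arbitrarily close to the identity in $C^N$, such that no pair in $\mathcal V$ is $M$-isospectral on $\Theta'(\Omega)$ for any $\Theta'$ in a $C^4$ neighborhood of $\Theta$.*

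PROOF: Choose vector fields $X_j$ and $Y_l$ supported in balls of radius $\kappa^{-A}$ about $x_j$ and $y_l$. We take them to be rescaled bumps whose normal components on $\partial\Omega$ are nonnegative with integral one. For $s,t\in\mathbf R^J$ put
$$\Theta_{s,t}=\mathrm{id}+\sum_js_jX_j+\sum_lt_lY_l,$$
$$\Phi(s,t)=F(\Theta_{s,t}\Omega,\rho_1;\cdot)-F(\Theta_{s,t}\Omega,\rho_2;\cdot)-e\ \in C(I).$$
Here $e$ is a signed sum of at most $2M$ functions $(k^2-\mu)^{-n}$ with $|\mu|\le M$. If the pair is $M$-isospectral on $\Theta_{s,t}\Omega$, then $\Phi(s,t)=0$ for some such $e$.

If $A=A(n)$ is large, then (2.6) and Propositions 2.3 and 4.1 give
$$\Big\|\sum_{j,l}c_{jl}\,\partial_{s_j}\partial_{t_l}\Phi(0,0)\Big\|_I\ge\kappa^{-3}\max|c_{jl}|.\tag{4.2}$$

Let $K=\kappa^{A_1}$, where $A_1=A_1(n,N)\ge3$ is large. For large $\kappa$, the sum of the $C^N$ norms of the vector fields is at most $K$. By Proposition 2.1 and a Neumann series, the pulled-back pencils have polynomially bounded inverses for $k\in I$ and $|s|_\infty,|t|_\infty\le1/K$.

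Formula (2.7) then gives two bounds on this set of parameters. The second and third derivatives of $\Phi$ have norm at most $K$ with respect to $|\cdot|_\infty$. Also, $\Phi$ is $K$-Lipschitz in $(\rho_1,\rho_2)$ for the $C^2$ norm.

Fix $(\rho_1,\rho_2,e)$. Choose $t$ uniformly in $[0,K^{-3}]^J$ and, independently, $s$ uniformly in $[0,K^{-6}]^J$. We claim that
$$\operatorname{Prob}\big\{\|\Phi(s,t)\|_I\le K^{-11}\big\}\le e^{-J}.\tag{4.3}$$

By (4.2) and the Hahn–Banach theorem, there is a real-linear map $\ell:C(I)\to(\mathbf R^J,|\cdot|_\infty)$ of norm at most $K$ that sends $\partial_{s_j}\partial_{t_l}\Phi(0,0)$ to the $j$th unit vector if $j=l$, and to zero otherwise. Taylor's formula gives
$$\ell\Phi(s,t)=\ell\Phi(0,t)+(H+\operatorname{diag}t)\,s+O\big(K^2(|s|_\infty^2+|s|_\infty|t|_\infty^2)\big),$$
where $H$ is a real matrix independent of $s$ and $t$. The remainder is $O(K^{-10})$.

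Put $\tilde t=K^3t\in[0,1]^J$ and $Q(\tilde t)=\det(K^3H+\operatorname{diag}\tilde t)$. For fixed $t$, a comparison of volumes bounds the conditional probability of the event in (4.3) by
$$\min\big\{1,\ (C/K)^J|Q(\tilde t)|^{-1}\big\}\le(C/K)^{J/2}|Q(\tilde t)|^{-1/2}.$$
The polynomial $Q$ is affine in each variable, and the coefficient of $\tilde t_1\cdots\tilde t_J$ is $1$. For real $\alpha\neq0$ and $\beta$ we have $\int_0^1|\alpha x+\beta|^{-1/2}dx\le3|\alpha|^{-1/2}$. Integrating one variable at a time gives $\int|Q|^{-1/2}d\tilde t\le3^J$, whatever $H$ is. This proves (4.3) for large $\kappa$.

On a fixed ball, a bounded set in $C^S$ has a $\delta$-net for the $C^2$ norm with at most $\exp(C\delta^{-n/(S-2)})$ elements [13]. Take a $K^{-13}$-net in $\mathcal V$ and a $K^{-12}$-net of functions $e$. The logarithm of the number of resulting triples is at most
$$C\kappa^{13nA_1/(S-2)}+C\log\kappa .$$
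Choose $S$ large enough for the preceding estimates and so that $13nA_1/(S-2)<\varepsilon/10$. This logarithm is then $o(J)$.

By (4.3), some $(s,t)$ satisfies $\|\Phi(s,t)\|_I>K^{-11}$ for all triples in the net. It then satisfies $\|\Phi(s,t)\|_I\ge K^{-11}/2$ for all triples. We have $\|\Theta_{s,t}-\mathrm{id}\|_{C^N}\le K^{-2}$, which tends to zero as $\kappa\to\infty$.

Finally, for fixed $\kappa$, (2.7) depends continuously on the diffeomorphism in $C^4$, uniformly over $\mathcal V$ and $I$. So a positive lower bound persists on a neighborhood of $\Theta_{s,t}$. ∎

We now define generic domains. Fix any smooth bounded connected domain $\Omega_*$. For $4\le N\le\infty$, let $\mathcal D^N$ be the set of $C^N$ embeddings $\Theta:\overline{\Omega_*}\to\mathbf R^n$. It is open in $C^N(\overline{\Omega_*};\mathbf R^n)$ and hence is a Baire space. A property holds on a *generic $C^N$ domain* if it holds on $\Omega=\Theta(\Omega_*)$ for all $\Theta$ in a dense $G_\delta$ subset of $\mathcal D^N$.

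**Proposition 4.3** *For $4\le N<\infty$, on a generic $C^N$ domain no separated pair is isospectral, and no open piece of the boundary is $C^\infty$. On a generic $C^\infty$ domain no separated pair of analytic indices is isospectral, and no open piece of the boundary is analytic.*

PROOF: Extend the indices to elements of $C_c^\infty(\mathbf R^n)$, and give that space the $C^4$ norm. Conditions (C1) and (C2) are open in $(\Theta,\rho_1,\rho_2)$. So each separated triple has a neighborhood $\mathcal U\times\mathcal W$ with the following property. For $\Theta\in\mathcal U$ and pairs in the $C^4$ closure of $\mathcal W$, the condition holds at the images under $\Theta$ of fixed points and vectors of $\partial\Omega_*$. By separability, countably many such neighborhoods cover all separated triples.

Suppose $N<\infty$. For an integer $M$, let $\mathcal V$ consist of the pairs in $\mathcal W$ whose $C^{S(n,N)}$ norms are at most $M$. Smooth embeddings are dense in $\mathcal U$. By Proposition 4.2, the set of $\Theta\in\mathcal U$ for which some pair in $\mathcal V$ is $M$-isospectral is nowhere dense. The union of these countably many sets is meager.

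Suppose $N=\infty$. Extend each analytic index using a cutoff from a fixed countable collection. By Cauchy's estimates, these extensions lie in a countable union of sets that are bounded in every $C^S$. Intersect $\mathcal W$ with these sets and apply Proposition 4.2 for all finite $N$. The exceptional set is again meager.

For the statements about the boundary, fix an open patch of $\partial\Omega_*$ and a cube in a coordinate hyperplane. Consider the embeddings that map the patch into the graph of a function on that cube with a prescribed $C^{N+1}$ bound, or with prescribed Cauchy bounds if $N=\infty$. A small rapid oscillation moves any embedding out of the closure of this set, so the set is nowhere dense. Countably many such sets cover the exceptional embeddings. ∎

**Theorem 4.4** *Let $n\ge2$ and $4\le N\le\infty$. On a generic $C^N$ domain, any two isospectral analytic indices are equal.*

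PROOF: Take a domain as in Proposition 4.3. Suppose $\rho_1(y)\ne\rho_2(y)$ at some $y\in\partial\Omega$. Label the indices so that $|b_1-1|\ge|b_2-1|$. Then $b_1\ne b_2$ and $2(b_1-1)\ne b_2-1$, so (C1) holds. This contradicts Proposition 4.3. Hence $\rho_1-\rho_2$ vanishes on $\partial\Omega$.

If a smooth function vanishes on $\partial\Omega$ and has nonzero gradient at a boundary point, then $\partial\Omega$ is smooth near that point. It is analytic there if the function is. Proposition 4.3 excludes this. By induction, all derivatives of $\rho_1-\rho_2$ vanish on $\partial\Omega$. Since $\Omega$ is connected, analyticity gives $\rho_1\equiv\rho_2$. ∎

Let $d_1$, $d_2$, and $d_0$ be the distances within $\overline\Omega$ for the metrics $\rho_1|dx|^2$, $\rho_2|dx|^2$, and $|dx|^2$. Recall that a metric on $\overline\Omega$ is *simple* if the boundary is strictly convex, there are no conjugate points, and any two points are joined by a unique geodesic.

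**Theorem 4.5** *Let $n\ge2$ and $4\le N<\infty$. On a generic $C^N$ domain, the following hold for all isospectral admissible indices $\rho_1$ and $\rho_2$.*

(i) *All derivatives of $\rho_1-\rho_2$, including the function itself, vanish on $\partial\Omega$.*

(ii) *If $\rho_1|dx|^2$ is simple and $d_1\le d_0$ on $\partial\Omega\times\partial\Omega$, then $\rho_1\equiv\rho_2$ in $\Omega$. In particular, this holds if $\rho_1|dx|^2$ is simple and $\rho_1<1$.*

PROOF: Part (i) was obtained in the proof of Theorem 4.4, which for finite $N$ uses analyticity only in its last sentence.

For (ii), letting $x\to y$ in $d_1\le d_0$ shows that $\rho_1<1$ on $\partial\Omega$. The same inequality gives $D_1=d_1$ on $\partial\Omega\times\partial\Omega$. By (i), the index $\rho_2$ satisfies (3.1), and $d_2/d_1\to1$ at the diagonal of $\partial\Omega\times\partial\Omega$.

We claim that $d_2\ge d_1$ on $\partial\Omega\times\partial\Omega$. Otherwise $d_2/d_1$ attains a minimum $\alpha<1$ at a pair of distinct points $(x_0,y_0)$.

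Consider a $D_2$-shortest curve between boundary points $x$ and $y$. By (3.1), each of its excursions into the second sheet has length at least some fixed $\delta>0$. Each excursion is also at least as long as the $d_1$-distance between its ends. Each remaining piece is at least $\alpha$ times as long as the $d_1$-distance between its ends. If there is an excursion, the total length is therefore at least
$$\alpha\,d_1(x,y)+(1-\alpha)\delta.$$
This exceeds $d_2(x,y)$ near $(x_0,y_0)$. For such pairs, then, all shortest curves lie in the first sheet, and $D_2=d_2<D_1$.

Almost every $x\in\partial\Omega$ is a point of differentiability of the Lipschitz function $d_2(\cdot,y_0)$ on $\partial\Omega$. At such a point, the tangential gradient fixes the direction in which a shortest geodesic arrives, so that geodesic is unique. By Sard's theorem for the exit map of the geodesics from $y_0$, almost every $x$ is also nonconjugate to $y_0$. So $\rho_2$ has regular pairs near $(x_0,y_0)$, and they form an open set.

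The tangential gradient of $D_2$ at one endpoint vanishes only if the geodesic is normal there. For a fixed endpoint, this happens for at most one position of the other. Moving $x$ and then $y$ slightly, we find that $(\rho_2,\rho_1)$ satisfies (C2). This contradicts Proposition 4.3 and proves the claim.

Put $f=(\rho_2/\rho_1)^{1/2}$ and $dV=\rho_1^{n/2}dx$. Every maximal geodesic $\Gamma$ of the simple metric is minimizing, so the claim gives $\int_\Gamma f\,ds\ge\int_\Gamma ds$. Integrating over all geodesics with Santaló's formula gives
$$\int_\Omega f\,dV\ge\int_\Omega dV.$$
On the other hand, (1.3) gives $\int_\Omega f^n\,dV=\int_\Omega dV$. Equality therefore holds in Hölder's inequality, and $f\equiv1$. ∎

## 5. ISOSPECTRAL INDICES ON EXCEPTIONAL DOMAINS

A symmetry of the domain produces isospectral indices for a trivial reason. One might hope that Theorem 4.4 holds on every domain without symmetries. It does not.

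**Theorem 5.1** *For every $n\ge2$ there is a bounded $C^\infty$ domain $\Omega\subset\mathbf R^n$, preserved by no Euclidean isometry other than the identity, that carries two different analytic indices with exactly the same transmission eigenvalues and multiplicities. The domain is diffeomorphic to a spherical shell, so it is simply connected for $n\ge3$.*

PROOF: Suppose that a Möbius transformation $\Psi$ maps $\overline\Omega$ onto itself. Let $|\Psi'|$ be its conformal factor, and put
$$\rho_1=|\Psi'|^2,\qquad\rho_2=|(\Psi^{-1})'|^2,\qquad \mathcal Kf=|\Psi'|^{(n-2)/2}\,f\circ\Psi .$$
Then $\rho_1\,(\rho_2\circ\Psi)=1$, and the Kelvin transform $\mathcal K$ satisfies $\Delta\mathcal K=\rho_1\mathcal K\Delta$. If $L_2(\lambda)(w,v)=(f,g)$, these identities give
$$L_1(\lambda)\big(-\mathcal Kw,\ \mathcal K(v+\lambda w)\big)=\big(\rho_1\mathcal K(f+\lambda g),\ -\rho_1\mathcal Kg\big).$$
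Thus the two pencils differ by invertible factors that are entire in $\lambda$. They have the same eigenvalues and multiplicities. In terms of (1.1), the map $\Psi$ exchanges the medium with the background.

It remains to choose $\Omega$ and $\Psi$. Let $Q$ be a rotation of order four, and let $Tx=Qx/|x|^2$, so that $T^2=Q^2$. Let $\Gamma$ be a small smooth $Q^2$-invariant perturbation of the sphere $|x|=2$. The map $T$ exchanges $\Gamma$ and $T\Gamma$, so it preserves the region $E$ between them.

Choose a point $e$ with $|e|$ large and $Q^2e\ne e$. Put
$$\iota(x)=\frac{x-e}{|x-e|^2},\qquad\Omega=\iota(E),\qquad\Psi=\iota\circ T\circ\iota^{-1}.$$
Then
$$\rho_1(\iota x)=\frac{|x-e|^4}{|x|^4\,|Tx-e|^4},\qquad\rho_2(\iota x)=\frac{|x-e|^4}{|x|^4\,|T^{-1}x-e|^4}.$$
Both indices are close to $16$ on one boundary component and close to $1/16$ on the other. So they are admissible and analytic. They are different because $Qe\ne Q^{-1}e$.

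To remove the symmetries, choose $p$ with $|p|=2$ and $|p-e|\ne|Q^2p-e|$. Let $Z$ be a tiny open subset of the sphere near $p$ such that $\iota(Z)$ has no nontrivial isometry. Let $\Gamma$ be a radial graph that leaves the sphere exactly over $Z\cup Q^2Z$.

An isometry of $\Omega$ preserves each boundary component. It therefore preserves the round sphere that contains most of $\iota(\Gamma)$, and hence the set $\iota(Z)\cup\iota(Q^2Z)$. The two parts of this set are far apart compared with their size, and they have different diameters by the choice of $p$. So the isometry preserves $\iota(Z)$ and is the identity. ∎
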